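\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\title{Hall's ray for forms of degree $n$ in $n$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\supp}{supp}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\maketitle

\begin{abstract}
  We prove that the Markov and Lagrange spectra of every nonsingular isotropic real form of degree
  $n$ in $n\geq3$ variables contain an interval starting at zero. More precisely, small gaps in the
  set of values of such a form on a lattice can be prescribed exactly.
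\end{abstract}

\section{Binary forms}

Let $P$ be a real form in $n$ variables. For a unimodular lattice $\Lambda\subset\R^n$ put
\[ M_P(\Lambda)=\inf_{x\in\Lambda\setminus\{0\}}|P(x)|,\qquad
   L_P(\Lambda)=\liminf_{x\in\Lambda,\ |x|\to\infty}|P(x)|. \]
The sets of values of $M_P$ and $L_P$ are the \emph{Markov spectrum} and the \emph{Lagrange
spectrum} of $P$. We call $P$ \emph{isotropic} if it has a zero in $\R^n\setminus\{0\}$, and
\emph{nonsingular} if its gradient has no zero in $\mathbb C^n\setminus\{0\}$.

The form $P=x_1x_2$ gives the two classical spectra. Above $1/3$ they consist of Markov's sequence
of isolated points. Near the origin there are no gaps at all: by a theorem of M.~Hall \cite{Hall}
both spectra contain a segment $[0,c^*]$ with $c^*>0$, called \emph{Hall's ray}. The proofs, which
rest on continued fractions, are presented in \cite{CF}.

The study of minima of general forms and star bodies over all lattices goes back to K.~Mahler
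\cite{Mahler}. P.~Sarnak \cite{Sarnak} treats the resulting sets as a case of what he calls bass
note spectra. For binary forms of higher degree the Markov spectrum was described by G.~Kotsovolis
\cite{Kotsovolis}.

\begin{theorem}[Kotsovolis]
  The Markov spectrum of a nonsingular isotropic binary form of degree at least $3$ is a segment
  $[0,c^*]$ with $c^*>0$.
\end{theorem}

\section{Forms in three or more variables}

For quadratic forms in more than two variables there is no ray. This follows from G.~Margulis's
proof of the Oppenheim conjecture, which we quote in the stronger version from \cite{DM}.

\begin{theorem}[Dani, Margulis] \label{t:DM}
  If a nonsingular isotropic quadratic form in $n\geq3$ variables is not proportional to a rational
  form, then its values at primitive integer points are dense in $\R$.
\end{theorem}

For a nonsingular isotropic form of degree $k$ and large $T$, the part of the star body
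$\{|P|<1\}$ lying in the shell $T<|x|<2T$ has volume of order $T^{n-k}$. In Kotsovolis's theorem
these volumes are summable over dyadic $T$, and in Theorem \ref{t:DM} they grow. Hall's theorem
belongs to the critical case $k=n$, in which every shell has about the same volume. In that case
W.~M.~Schmidt's metric theorem \cite{Schmidt} gives $M_P=L_P=0$ for almost all lattices.

The most studied critical form with $n\geq3$ is the singular form $x_1\cdots x_n$. According to a
conjecture that goes back to J.~W.~S.~Cassels and H.~P.~F.~Swinnerton-Dyer \cite{CSD}, its Markov
spectrum is countable; see \cite{EKL} for a partial result.

Hall rays in higher dimensions are known in other settings. J.~Parkkonen and F.~Paulin \cite{PP}
found them for negatively curved manifolds. For Diophantine approximation of vectors, density of
the Lagrange spectrum was recently studied by D.~Kleinbock \cite{Kleinbock}, and a Hall ray in
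dimension two was obtained by Y.~Cheung, Z.~W.~Wang and R.~Zhang \cite{CWZ}. All these problems
can be expressed in terms of a flow.

\section{Nonsingular forms of critical degree}

A nonsingular form of degree at least $3$ has only finitely many linear automorphisms, so no flow
preserves it and no continued fraction algorithm is available. To our knowledge, it was not known
for any nonsingular isotropic form of degree $n$ in $n\geq3$ variables, even for a ternary cubic,
whether either spectrum contains an interval. We show that Hall's theorem holds for all such
forms.

\begin{theorem} \label{t:ray}
  Let $P$ be a nonsingular isotropic real form of degree $n$ in $n\geq3$ variables. There is a
  $c^*>0$ such that for every $c\in[0,c^*]$ some unimodular lattice $\Lambda$ satisfies
  \[ M_P(\Lambda)=L_P(\Lambda)=c. \]
\end{theorem}

\section{Prescribed gaps}

We write $\Lambda'$ for the set of primitive vectors of $\Lambda$, and $|E|$ for the Lebesgue
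measure of a set $E$.

\begin{definition}
  Let $F\subset\R$ be the closure of an open set. The components of $\R\setminus F$ are the
  \emph{gaps} of $F$. We say that $F$ has \emph{$c$-small gaps} if all its gaps $J$ lie in $(-1,1)$
  and $\sum_J|J|^{1/2}\leq c$.
\end{definition}

We deduce Theorem \ref{t:ray} from the following statement, in which the closure of the whole set
of values is prescribed. It should be compared with Theorem \ref{t:DM}.

\begin{theorem} \label{t:main}
  Let $P$ be a nonsingular isotropic real form of degree $n$ in $n\geq3$ variables. There is a
  $c_0\in(0,1)$ with the following property. Suppose that $F$ has $c_0$-small gaps, and that $F=-F$
  if $n$ is odd. Then there is a unimodular lattice $\Lambda$ with
  \[ \overline{P(\Lambda')}=F. \]
\end{theorem}

To obtain Theorem \ref{t:ray}, take $F=\R\setminus(-c,c)$ with $0\leq c\leq c_0^2/2$. Then
$|P|\geq c$ on $\Lambda'$, hence on $\Lambda\setminus\{0\}$, and every interval $(c,c+\e)$ contains
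infinitely many values of $P$.

The proof has two parts. We construct a family of sheared lattices such that every interval inside
$F$ contains the value of $P$ at some primitive vector \emph{throughout the family}. We then use
the parameter of the shear to keep all primitive vectors out of the gaps.

The first part uses nested sets, on each of which one more vector has an almost prescribed value.
Constructions of this kind were applied to linear forms by O.~German and N.~Moshchevitin \cite{GM}
and to geodesics in \cite{PP}. The second part uses the method of Y.~Peres and W.~Schlag \cite{PS};
see also \cite{BV}. At a critical rate that method normally loses a logarithm. We avoid the loss by
an $L^2$ estimate for transversal hyperplanes, in the manner of A.~C\'ordoba \cite{Cordoba} and of
the high--low method of L.~Guth, N.~Solomon and H.~Wang \cite{GSW}.

\section{Proof of Theorem \ref{t:main}}

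\subsection{Shears and mean values}

Implied constants depend only on $P$ unless we say otherwise. A number is \emph{dyadic} if it is an
integer power of $2$. The \emph{direction} of a vector $x\neq0$ is $x/|x|$. After a rotation we may
assume that $P$ does not vanish at any of the standard basis vectors.

Let $\Sigma=\{u\in\R^n:|u|=1,\ P(u)=0\}$. This is a compact smooth manifold of dimension $n-2$; let
$du$ be its normalized surface measure. For $u\in\Sigma$ let $\pi=\pi_u$ be the orthogonal
projection onto $u^\perp$, and define the shears
\[ g_\xi x=g_{u,\xi}\,x=x+\langle\xi,\pi x\rangle u,\qquad\xi\in\R^n. \]
They satisfy $\det g_\xi=1$, $g_\xi g_{\xi'}=g_{\xi+\xi'}$, $\pi g_\xi=\pi$ and
$\|g_\xi-1\|\leq|\xi|$. The derivative $\partial_uP$ vanishes on the line $\R u$, so
\begin{equation} \label{eq:du}
  |\partial_uP(x)|\ll|x|^{n-2}|\pi x|.
\end{equation}
The speed at which the shears change $P(x)$ is measured by
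\[ t(x)=t_u(x)=\min\left(1,\frac{|\partial_uP(x)|\,|\pi x|}{|x|^n}\right). \]
Thus $|\partial_uP(x)|\,|\pi x|\asymp t(x)|x|^n$. The function $t$ is a Lipschitz function of the
direction of $x$, uniformly in $u$.

Let $X$ be the space of unimodular lattices in $\R^n$ with its invariant probability measure. For a
function $f$ on $\R^n$ put $\widehat f(\Lambda)=\sum_{x\in\Lambda'}f(x)$. We use the formulas of
C.~L.~Siegel \cite{Siegel} and C.~A.~Rogers \cite{Rogers}: if $n\geq3$ and $f$, $\Phi$ are
non-negative Borel functions, then
\begin{equation} \label{eq:SR}
  \int_X\widehat f\,d\Lambda=\frac1{\zeta(n)}\int f,\qquad
  \int_X\sum_{\substack{x,y\in\Lambda'\\ y\neq\pm x}}\Phi(x,y)\,d\Lambda=
  \frac1{\zeta(n)^2}\iint\Phi.
\end{equation}
In particular, for real $f\in L^1\cap L^2$,
\begin{equation} \label{eq:variance}
  \int_X\left(\widehat f-\frac1{\zeta(n)}\int f\right)^2d\Lambda\leq2\int f^2.
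\end{equation}

\subsection{Thin sets}

Let $\eta\in(0,1)$ be a constant; its value is fixed in \eqref{eq:eta} below. By $E^r$ we denote
the open $r$-neighbourhood of a set $E$.

\begin{definition}
  Let $0<r\leq\rho$. A set $E\subset\R^n$ is \emph{$(r,\rho,p)$-thin} if
  $|E^r\cap\mathcal B|\leq p\rho^n$ for every ball $\mathcal B$ of radius $\rho$. We call $r$ the
  \emph{resolution} and $p(\rho/r)^\eta$ the \emph{weight} of $E$.
\end{definition}

Dilations do not change the weight. The next lemma is a form of the Peres--Schlag argument.

\begin{lemma} \label{l:thin}
  There is a $\delta=\delta(n,\eta)>0$ with the following property. Let $E_\alpha$ be countably many
  $(r_\alpha,\rho_\alpha,p_\alpha)$-thin sets with $\rho_\alpha\leq1$. Suppose that for each
  $l\geq1$ the sets with $2^{-l}<r_\alpha\leq2^{1-l}$ have total weight at most $\delta$. Then some
  point of the unit ball lies in no $E_\alpha$.
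\end{lemma}

\begin{proof}
  Let $Q_0$ be a closed cube of diameter $1$ centred at the origin. Its closed dyadic subcubes of
  level $l$ have diameter $2^{-l}$. Let $Q_l$ be the union of the cubes of level $l$ that lie in
  $Q_{l-1}$ and meet no $E_\alpha$ with $2^{-l}<r_\alpha\leq2^{1-l}$. We prove by induction that
  $|Q_l|\geq2^{-\eta}|Q_{l-1}|$. The lemma then follows by compactness.

  The cubes removed at step $l$ because of $E_\alpha$ lie in $E_\alpha^{r_\alpha}$. Define $k$ by
  $2^{-k-1}<\rho_\alpha\leq2^{-k}$, so that $0\leq k\leq l-1$. A cube of level $k$ lies in a ball of
  radius $\rho_\alpha$ and has volume $\gg\rho_\alpha^n$. Hence, by the induction hypothesis,
  \[ |E_\alpha^{r_\alpha}\cap Q_{l-1}|\leq|E_\alpha^{r_\alpha}\cap Q_k|\ll p_\alpha|Q_k|\leq
     p_\alpha2^{\eta(l-1-k)}|Q_{l-1}|\ll p_\alpha(\rho_\alpha/r_\alpha)^\eta|Q_{l-1}|. \]
  So the proportion removed at step $l$ is $O(\delta)$, which is less than $1-2^{-\eta}$ for small
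  $\delta$.
\end{proof}

\subsection{Counting hyperplanes}

Put
\[ B=2n,\qquad A=16B,\qquad a_i=2^{-A^i},\qquad K_i=a_i^{-B}. \]
Thus $a_{i+1}=a_i^A$ and $K_i=a_{i+1}^{-1/16}$.

By the \emph{angle} between two lines we mean the sine of the usual angle. This is a metric on the
projective space, and its closed balls will be called \emph{caps}. The angle between two
hyperplanes is the angle between their normals.

Let $\mathcal H$ be a finite family of affine hyperplanes in $\R^n$, with repetitions allowed. Let
$N(z,K,\omega)$ be the number of its members that pass within distance $K$ of $z$ and have their
normal in the cap $\omega$. We omit $\omega$ when it is the whole space.

\begin{definition}
  Given $C\geq1$, $0<\mu\leq1$ and an integer $I\geq4$, we call a point $z$ \emph{admissible} if

  $1)$ $N(z,K_i,\omega)\leq CK_i\min(\mu,\sqrt a)$ for $I-3\leq i\leq I$ and every cap $\omega$ of
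  radius $a\geq a_i$;

  $2)$ any two members of $\mathcal H$ within distance $K_{I-2}$ of $z$ make an angle greater than
  $a_{I-1}$.
\end{definition}

The following lemma carries this information down from the scale $K_I$ to a scale that does not
depend on $I$.

\begin{lemma} \label{l:hyperplanes}
  Let $\eta\leq(16A^2B)^{-1}$, let $i_0$ be large in terms of $n$ and $C$, and let $I\geq i_0+4$.
  There are finitely many thin sets, with $r=1$, $\rho\leq K_I$ and total weight
  $O(a_{i_0}^{1/2})$, such that every admissible point $z$ outside these sets satisfies
  \[ N(z,K_{i_0})\ll(\mu+a_{i_0})K_{i_0}. \]
  The implied constants depend only on $n$ and $C$.
\end{lemma}

\begin{proof}
  For each dyadic $a\leq1$ fix a collection $\Omega_a$ of $O(a^{1-n})$ caps of radius $2a$ such that
  every cap of radius $a$ lies in one of them. Put $m_a=C\min(\mu,\sqrt{2a})$. We call $z$
  \emph{$i$-regular} if it is admissible and
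  \[ N(z,K_k,\omega)\leq K_k(m_a+a_k) \]
  whenever $i\leq k\leq I$, $a\in[a_k,1]$ is dyadic and $\omega\in\Omega_a$. For such $z$ and $k$,
  and for every cap $\omega$ of radius $a\geq a_k$, we have
  \begin{equation} \label{eq:regular}
    N(z,K_k,\omega)\ll K_k\sqrt a,\qquad N(z,K_k)\ll(\mu+a_k)K_k\ll K_k.
  \end{equation}
  Admissible points are $(I-3)$-regular. So it suffices, for each $i$ with $i_0\leq i\leq I-4$, to
  cover the $(i+1)$-regular points that are not $i$-regular by thin sets of total weight
  $O(a_i^{1/2})$.

  Fix such an $i$, let $G$ be the set of $(i+1)$-regular points, and put
  \[ K=K_i,\qquad K'=K_{i+1},\qquad R=K_{i+2}/4. \]
  Write $\ell_H$ for a signed distance to $H$, and $\mathcal B(z,R)$ for the open ball with centre
  $z$ and radius $R$. For dyadic $a\in(a_{I-1},a_{i+2}]$ let $\nu_a(y)$ be the number of ordered
  pairs of members of $\mathcal H$ that make an angle in $(a/2,a]$ and both pass within $K'$ of $y$.
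  Put
  \[ Z_a=\Big\{z\in G:\ \int_{\mathcal B(z,R)}\nu_a>a^{1/4}R^n\Big\}. \]
  Let $Y$ be the set of points of $G$ that are not $i$-regular and lie in no $Z_a$.

  \medskip
  \emph{The sets $Z_a$.} Let $k$ be the least index with $a_k\leq a$. Then $i+2\leq k\leq I-1$ and
  $a_k>a^A$. Put
  \[ \rho=K_{k+1}/10,\qquad\Delta=K_k/(10a). \]
  We have $K'\leq\Delta\leq\rho\leq a^{-A^2B}$. Let $\mathcal B$ be a ball of radius $\rho$ that
  meets $Z_a^1$. Take a maximal $2R$-separated set $z_1,\ldots,z_s$ in $Z_a\cap\mathcal B^1$, and let
  $V$ be the union of the disjoint balls $\mathcal B(z_j,R)$. Then
  \begin{equation} \label{eq:Za}
    |Z_a^1\cap\mathcal B|\ll sR^n\leq a^{-1/4}\int_V\nu_a.
  \end{equation}

  Every hyperplane contributing to this integral passes within $K_{k+1}$ of $z_1$. By
  \eqref{eq:regular} there are $O(\rho)$ of them. Fix one, $H$, and tile $\R^n$ by cubes of diameter
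  $\Delta$. Only $O((\rho/\Delta)^{n-1})$ cubes contain a point of $V$ within $K'$ of $H$. Let $Q$ be
  such a cube and $y_0\in Q\cap\mathcal B(z_j,R)$ such a point.

  Suppose that $H'$ makes an angle in $(a/2,a]$ with $H$ and that some $y\in Q$ is within $K'$ of
  both. Choose the signs so that $|\nabla\ell_H-\nabla\ell_{H'}|\leq2a$. Then
  \[ |\ell_{H'}(z_j)|\leq R+|\ell_H(y_0)|+|\ell_{H'}(y)-\ell_H(y)|+2a\Delta\leq
     R+3K'+K_k/5\leq K_k. \]
  By \eqref{eq:regular}, applied at $z_j$, there are $O(K_k\sqrt a)$ such $H'$. For each of them,
  the points of $Q$ within $K'$ of both $H$ and $H'$ fill a volume $O(K'^2a^{-1}\Delta^{n-2})$.
  Therefore
  \[ \int_V\nu_a\ll\rho\cdot(\rho/\Delta)^{n-1}\cdot K_k\sqrt a\cdot K'^2a^{-1}\Delta^{n-2}
     \ll K'^2\sqrt a\,\rho^n. \]
  Since $K'^2=a_{i+2}^{-1/8}\leq a^{-1/8}$, it follows from \eqref{eq:Za} that $Z_a$ is
  $(1,\rho,O(a^{1/8}))$-thin. Its weight is $O(a^{1/16})$. The sum of these weights over $a$ is
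  $O(a_{i+2}^{1/16})=O(a_i)$.

  \medskip
  \emph{The set $Y$.} Put
  \[ \beta=\frac{\one_{[-K-1,K+1]}}{K+1}-\frac{\one_{[-K'+1,K'-1]}}{K'-1},\qquad
     S_\omega(y)=\sum_{H\text{ with normal in }\omega}\beta(\ell_H(y)). \]
  Then $|\beta|\leq1$, $\int\beta=0$, $\int|\beta|\leq4$ and $\int\beta^2\ll1/K$.

  Let $z\in Y$ and $|y-z|<1$. For some dyadic $a\in[a_i,1]$ and some $\omega\in\Omega_a$ we have
  $N(z,K,\omega)>K(m_a+a_i)$, while $N(z,K',\omega)\leq K'(m_a+a_{i+1})$. As $i_0$ is large, this
  gives
  \begin{equation} \label{eq:large}
    S_\omega(y)\geq\frac{N(z,K,\omega)}{K+1}-\frac{N(z,K',\omega)}{K'-1}\geq
    a_i-a_{i+1}-O(1/K)\geq\frac{a_i}2.
  \end{equation}
  There are $O(a_i^{1-n})$ possibilities for $\omega$.

  Let $\mathcal B$ be a ball of radius $R/5$ that meets $Y^1$. Then
  $\mathcal B\subset\mathcal B(z_0,R/2)$ for some $z_0\in Y$. The function
  $\chi(y)=\max(0,1-|y-z_0|/R)$ is at least $1/2$ on $\mathcal B$. We claim that for every cap
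  $\omega$
  \begin{equation} \label{eq:L2}
    \int S_\omega^2\,\chi\ll R^n/K.
  \end{equation}
  Expand the square. Only hyperplanes within $R+K'\leq K_{i+2}\leq K_{I-2}$ of $z_0$ contribute.
  There are $O(R)$ of them, and their pairwise angles exceed $a_{I-1}$.

  Each diagonal term is $O(R^{n-1}/K)$. Since $z_0$ lies in no $Z_a$, the pairs with angle at most
  $a_{i+2}$ contribute at most
  \[ \sum_a\int_{\mathcal B(z_0,R)}\nu_a\ll a_{i+2}^{1/4}R^n\leq R^n/K. \]
  Now let $H,H'$ make an angle $\alpha>a_{i+2}$. Take a unit vector $e$ parallel to $H$ with
  $\partial_e\ell_{H'}=\alpha$. On a line parallel to $e$ the function $\beta(\ell_H)$ is constant.
  On the same line $\beta(\ell_{H'})$ has integral zero, has $L^1$-norm at most $4/\alpha$, and is
  supported on a segment of length at most $2K'/\alpha$. As $\chi$ is $R^{-1}$-Lipschitz, the
  integral of $\beta(\ell_{H'})\chi$ over the line is $O(K'R^{-1}\alpha^{-2})$. The integral of
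  $|\beta(\ell_H)|$ over the projection of $\mathcal B(z_0,R)$ to $e^\perp$ is $O(R^{n-2})$. So the
  $O(R^2)$ pairs of this kind contribute
  \[ \ll K'R^{n-1}a_{i+2}^{-2}\ll a_{i+2}^{B-3}R^n\leq R^n/K. \]
  This proves \eqref{eq:L2}.

  By \eqref{eq:large}, \eqref{eq:L2} and Chebyshev's inequality,
  \[ |Y^1\cap\mathcal B|\ll a_i^{-1-n}R^n/K\leq a_iR^n. \]
  Thus $Y$ is $(1,R/5,O(a_i))$-thin. Since $R\leq a_i^{-A^2B}$, its weight is $O(a_i^{1/2})$.
\end{proof}

\subsection{Volumes and typical lattices}

\begin{lemma} \label{l:volume}
  There is a $\gamma=\gamma(P)\in(0,1]$ with the following property. Let $T>0$, let
  $J\subset[-M,M]$ be an interval, and consider the set of $x$ with $T/4<|x|<4T$ and $P(x)\in J$.

  $1)$ The part of this set where the direction of $x$ is within distance $a$ of a given unit
  vector has volume $O(|J|a^{n-2})$. In particular, the whole set has volume $O(|J|)$.

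  $2)$ For $u\in\Sigma$ and $\tau>0$, the part where $t_u(x)\leq\tau$ has volume
  $O\big(|J|(\tau+MT^{-n})^\gamma\big)$.
\end{lemma}

\begin{proof}
  The degree of $P$ equals the dimension, so a dilation reduces both statements to $T=1$. On the
  shell we then have $|\nabla P|\gg1$. Split the shell into $n$ parts with $|\partial P/\partial
  x_i|\gg1$ on the $i$-th part, and let $x'$ denote the coordinates other than $x_i$. For fixed $x'$
  the polynomial $P$ has at most $n$ intervals of monotonicity in $x_i$. So the values of $x_i$ for
  which $x$ is in the $i$-th part and $P(x)\in J$ form a set of measure $O(|J|)$. It remains to
  bound the measure of the set of possible $x'$.

  In $1)$ the point $x$ lies within $O(a)$ of a segment of bounded length. Hence $x'$ ranges over a
  set of measure $O(a^{n-2})$.

  In $2)$ we may assume that $\tau+M<1$. By \eqref{eq:du}, $|\partial_uP(x)|\ll\sqrt\tau$. Let
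  $\mathcal R_u(x')$ be the resultant of $P$ and $\partial_uP$, regarded as polynomials in $x_i$ of
  formal degrees $n$ and $n-1$. It is a combination of $P$ and $\partial_uP$ whose coefficients are
  polynomials in $u$ and $x$. Therefore
  \[ |\mathcal R_u(x')|\ll\sqrt{\tau+M}. \]
  A nonsingular form in $n\geq3$ variables is irreducible. The form $\partial_uP$ has smaller
  degree, and it is not zero, since otherwise $\nabla P(u)=\nabla P(0)=0$. The leading coefficient
  of $P$ in $x_i$ is a non-zero constant. Hence $\mathcal R_u$ is a non-zero polynomial. By
  compactness of $\Sigma$, its largest coefficient is bounded away from zero.

  For a polynomial of degree at most $d$ with a coefficient $\gg1$, the part of a fixed ball where
  its modulus is at most $s$ has measure $O(s^{1/d})$ (the Remez inequality; see, for instance,
  \cite{CW}). This proves $2)$.
\end{proof}

From now on
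\begin{equation} \label{eq:eta}
  \kappa=\frac1{A^5B},\qquad\eta=\frac{\kappa\gamma}{4n^2},
\end{equation}
and $\delta$ is the constant of Lemma \ref{l:thin}.

For a dyadic $T\geq K_4$ let $I=I(T)$ be the largest index with $K_I\leq T$. For a lattice
$\Lambda$ put
\[ \Lambda'(T,K)=\{x\in\Lambda':\ T/2<|x|<3T,\ |P(x)|\leq K\}. \]

\begin{definition}
  Given a constant $C_0$, we call $\Lambda$ \emph{$T$-typical} if

  $1)$ for $I-3\leq i\leq I$, every $a\geq a_i$ and every unit vector $\theta$, at most
  $C_0K_ia^{n-2}$ vectors of $\Lambda'(T,K_i)$ have direction within distance $a$ of $\theta$;

  $2)$ the directions of any two distinct vectors of $\Lambda'(T,K_{I-2})$ are more than
  $\sqrt{a_{I-1}}$ apart.
\end{definition}

Let $\mathcal E_T\subset X$ be the set of lattices $g\Lambda$, where $\Lambda$ is not $T$-typical,
$g\in\mathrm{SL}_n(\R)$ and $\|g-1\|<T^{-n}$. This set is open.

\begin{lemma} \label{l:typical}
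  For a suitable $C_0=C_0(P)$ and all large $T$, the measure of $\mathcal E_T$ is $O(T^{-\kappa})$.
\end{lemma}

\begin{proof}
  On vectors with $T/2<|x|<3T$ the map $g$ changes $P$ by $O(1)$ and the direction by $O(T^{-n})$.
  In particular, it takes $\Lambda'(T,K_i)$ into the set
  \[ \mathcal A_i=\{x:\ T/4<|x|<4T,\ |P(x)|<2K_i\}. \]

  For each dyadic $a\in[a_i,2]$ fix an $a$-net of $O(a^{1-n})$ points on the unit sphere. Suppose
  that $\Lambda$ violates $1)$. Then, for some such $a$, more than $C_0K_ia^{n-2}$ primitive vectors
  of $g\Lambda$ lie in $\mathcal A_i$ and have direction within $5a$ of one point of the net. By
  \eqref{eq:SR}, \eqref{eq:variance} and Lemma \ref{l:volume}, the number of such vectors has mean
  and variance $O(K_ia^{n-2})$ over $X$. If $C_0$ is large, Chebyshev's inequality bounds the total
  measure of these events, for a given $i$, by
  \[ O\Big(\sum_aa^{1-n}K_i^{-1}a^{2-n}\Big)=O(a_i^3). \]

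  If $\Lambda$ violates $2)$, then $g\Lambda$ has two distinct primitive vectors in
  $\mathcal A_{I-2}$ whose directions are at most $2\sqrt{a_{I-1}}$ apart. By \eqref{eq:SR} and Lemma
  \ref{l:volume}, the mean number of such pairs is
  $O(K_{I-2}^2\sqrt{a_{I-1}})=O(a_{I-1}^{3/8})$.

  So $\mathcal E_T$ has measure $O(a_{I-3})$. Finally, $T<K_{I+1}=a_{I-3}^{-A^4B}$ gives
  $a_{I-3}<T^{-\kappa}$.
\end{proof}

\subsection{Avoiding the gaps}

Let $\sigma>0$ be a small constant and let $T_0=\sigma^{-1/\kappa}$. We shall choose first $\sigma$
and then $c_0$. Implied constants do not depend on them or on $F$.

The vectors that are short, or on which the shears act slowly, form the set
\[ \mathcal D_u=\big\{x\neq0:\ t_u(x)<8(\sigma|x|^\kappa)^{-1/(2n)}\big\}. \]
Put $\mathcal S_1=\{|x|<2\}$, and $\mathcal S_T=\{T/2<|x|<2T\}$ for dyadic $T\geq2$. For a gap $J$
of $F$ let
\[ \mathcal D_{u,T,J}=\big\{g_{u,\xi}\,x:\ x\in\mathcal D_u\cap\mathcal S_T,\ P(x)\in J,\
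   |\xi|<|J|T^{-n}\big\}. \]
With $T$ running over dyadic numbers, define functions on $\R^n$ and on $X$ by
\[ h_u=\sum_{T\geq1}\sum_J\big(T^n/|J|\big)^\eta\,\one_{\mathcal D_{u,T,J}},\qquad
   q=\sum_{T\geq T_0}T^{n\eta}\,\one_{\mathcal E_T}, \]
and put
\[ \Psi(\Lambda,u)=\int_{|\xi|<2}\big(q+\widehat{h_u}\big)(g_{u,\xi}\Lambda)\,d\xi. \]
The sets $\mathcal E_T$ are open in $X$, and the sets $\{(u,x):x\in\mathcal D_{u,T,J}\}$ are open in
$\Sigma\times\R^n$. By Fatou's lemma, $\Psi$ is lower semicontinuous on $X\times\Sigma$.

\begin{lemma} \label{l:avoid}
  The constants $\sigma$ and $c_0$ can be chosen so that for every $F$ with $c_0$-small gaps the
  following holds.

  $1)$ We have $q\in L^2(X)$, $\iint h_u(x)\,dx\,du<\infty$ and $\iint\Psi\,d\Lambda\,du<\delta/4$.

  $2)$ If $\Psi(\Lambda,u)\leq\delta/2$, then there is a $\xi$ with $|\xi|\leq1$ such that
  $P(g_{u,\xi}\,x)\in F$ for all $x\in\Lambda'$.
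\end{lemma}

\begin{proof}
  Lemma \ref{l:typical} gives
  \[ \|q\|_2\ll\sum_{T\geq T_0}T^{n\eta-\kappa/2}\ll\sigma^{1/4}. \]
  On $\mathcal D_{u,T,J}$ the values of $P$ lie within $O(|J|)$ of $J$. If $T\geq2$, then on this
  set also $T/4<|x|<4T$ and $t_u(x)\ll(\sigma T^\kappa)^{-1/(2n)}$. So by Lemma \ref{l:volume}
  \[ |\mathcal D_{u,T,J}|\ll\sigma^{-1}|J|\,T^{-\kappa\gamma/(2n)}. \]
  For $T=1$ we discard the ball $|x|\leq|J|^{1/n}$ and apply Lemma \ref{l:volume} to the remaining
  $O(\log(2/|J|))$ dyadic shells. This gives $|\mathcal D_{u,1,J}|\ll|J|^{3/4}$. In view of
  \eqref{eq:eta} we obtain $\int h_u\ll\sigma^{-1}c_0$. By \eqref{eq:SR} and the invariance of the
  measure on $X$,
  \begin{equation} \label{eq:meanPsi}
    \iint\Psi\,d\Lambda\,du\ll\sigma^{1/4}+\sigma^{-1}c_0.
  \end{equation}

  Now fix $(\Lambda,u)$ with $\Psi(\Lambda,u)\leq\delta/2$. We shall apply Lemma \ref{l:thin} to
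  four kinds of sets in the space of the parameter $\xi$.

  \medskip
  \emph{Sets of the first and second kind.} For $T\geq T_0$ take the set of $\xi$ in the unit ball
  for which $g_\xi\Lambda$ is not $T$-typical, with resolution $T^{-n}$. For $T\geq1$ and a gap $J$
  take the set of $\xi$ in the unit ball for which $g_\xi\Lambda'$ contains a vector
  $x\in\mathcal D_u\cap\mathcal S_T$ with $P(x)\in J$, with resolution $|J|T^{-n}$.

  On the corresponding neighbourhoods of these sets we have $|\xi|<2$ and, respectively,
  $g_\xi\Lambda\in\mathcal E_T$ or $g_\xi\Lambda'\cap\mathcal D_{u,T,J}\neq\varnothing$. So all these
  sets are thin with $\rho=1$, and their total weight is at most $\Psi(\Lambda,u)\leq\delta/2$.

  \medskip
  \emph{Pieces of the cone $P=0$.} Let $\e=\e(P)$ be a small constant. For each dyadic $L\geq1$
  choose a maximal $(\e/L)$-separated subset $\Theta_L$ of
  \[ \{\theta\in\Sigma:\ 1/(2L)<t(\theta)\leq1/L\}, \]
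  and put $\mu_L=(\e/L)^{n-2}$. For $\theta\in\Theta_L$ consider the vectors with $1<|x|<2$ and
  direction at distance less than $\e/(2L)$ from $\theta$. These sets are disjoint, each has volume
  $\gg\mu_L/L$, and on them $|P|\ll1/L$ and $t\ll1/L$. So Lemma \ref{l:volume} gives
  \begin{equation} \label{eq:patches}
    \mu_L\cdot\#\Theta_L\ll L^{-\gamma}.
  \end{equation}

  Let $\mathcal K_\theta$ be the convex cone of vectors with direction within $2\e/L$ of $\theta$.
  For small $\e$ we have $1/(4L)\leq t\leq2/L$ on $\mathcal K_\theta$. Hence, with constants
  independent of $\e$,
  \begin{equation} \label{eq:cone}
    |\partial_uP(x)|\gg|x|^{n-1}/L,\qquad|\pi x|\gg|x|/L\qquad(x\in\mathcal K_\theta).
  \end{equation}

  Let $y,y'\in\Sigma$ be within $\e/L$ of $\theta$, and let $\alpha$ be the angle between the lines
  spanned by $\pi y$ and $\pi y'$. Then
  \begin{equation} \label{eq:sheet}
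    |y-y'|\ll L\alpha.
  \end{equation}
  Indeed, by \eqref{eq:cone} and the smallness of $\e$, the vectors $\pi y$ and $\pi y'$ have
  comparable lengths and positive inner product. So $y''=(|\pi y|/|\pi y'|)\,y'$ satisfies
  $|\pi(y''-y)|\leq2\alpha$. Since $P(y)=P(y'')=0$, the mean value theorem and \eqref{eq:cone} give
  $|\langle y''-y,u\rangle|\ll L\alpha$. Thus $|y''-y|\ll L\alpha$, and \eqref{eq:sheet} follows.

  \medskip
  \emph{Families of hyperplanes.} Consider a triple $(T,L,\theta)$ with $T,L$ dyadic,
  $\theta\in\Theta_L$ and
  \begin{equation} \label{eq:long}
    L^{2n}\leq\sigma T^\kappa.
  \end{equation}
  In particular $T\geq T_0$. Let $I=I(T)$, and let $i_0$ be the least index with
  $a_{i_0}\leq\sigma L^{-2n}$. Then $a_{i_0}>(\sigma L^{-2n})^A$, so \eqref{eq:long} gives
  $K_{i_0+4}\leq T$, that is, $I\geq i_0+4$. For small $\sigma$ the index $i_0$ is large and
  \[ 1/T\leq a_I\leq a_{i_0}\leq\mu_L\leq\e/L. \]

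  The \emph{piece} of the triple is the set of zeros $y$ of $P$ with $T\leq|y|<2T$ and direction
  within $\e/L$ of $\theta$. If $y$ is in the piece and $|s|\leq1$, then $T/2<|y+su|<3T$, and the
  direction of $y+su$ is within $O(1/T)$ of that of $y$. By \eqref{eq:long} it follows that
  $y+su\in\mathcal K_\theta$, and so
  \begin{equation} \label{eq:speed}
    |\partial_uP(y+su)|\,|\pi y|\asymp T^n/L.
  \end{equation}

  Let $x\in\Lambda'$ be such that the line $x+\R u$ meets the piece. The intersection is a single
  point $y$, because $\mathcal K_\theta$ is convex and $\partial_uP\neq0$ on it. The set
  \[ H_x=\{\xi:\ g_\xi x=y\} \]
  is a hyperplane with normal $\pi x=\pi y$. Let $\mathcal H$ be the finite family of those $H_x$
  that meet the ball $|\xi|\leq2$.

  We pass to the coordinate $z=\lambda T^n\xi/L$, where $\lambda=\lambda(P)\geq1$ is a large
  constant. If $z$ is at signed distance $d$ from $H_x$, then
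  \[ g_\xi x=y+su,\qquad s=\frac{dL|\pi y|}{\lambda T^n}, \]
  and $|d|\leq K_I$ implies $|s|\leq1$. By \eqref{eq:speed} and the choice of $\lambda$:
  \begin{quote}
    $(*)$ as long as $|s|\leq1$, the value $P(g_\xi x)$ is a monotone function of $d$ alone; it
    vanishes at $d=0$, and the modulus of its derivative is $\gg1$ and at most $1$.
  \end{quote}

  We claim that if $g_\xi\Lambda$ is $T$-typical, then $z$ is admissible for $\mathcal H$, with
  $\mu=\mu_L$ and a constant $C=C(P)$. Let $I-3\leq i\leq I$. Consider the $H_x$ that pass within
  $K_i$ of $z$ and have their normal in a cap of radius $a\geq a_i$. By $(*)$ the corresponding
  vectors $g_\xi x$ are distinct elements of $(g_\xi\Lambda)'(T,K_i)$. By \eqref{eq:sheet} their
  directions are within $O(b)$ of each other, where
  \[ b=\min(\e/L,\,La),\qquad a_i\leq b\leq\min(1,\sqrt a). \]
  So their number is $\ll K_ib^{n-2}\leq K_i\min(\mu_L,\sqrt a)$. This is condition $1)$ of
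  admissibility.

  If two hyperplanes within $K_{I-2}$ of $z$ made an angle at most $a_{I-1}$, we would get in the
  same way two vectors of $(g_\xi\Lambda)'(T,K_{I-2})$ with directions $O(La_{I-1})$ apart. Since
  $L\leq1/a_{i_0}$ and $I\geq i_0+4$, this is less than $\sqrt{a_{I-1}}$, contrary to typicality.
  The claim is proved.

  \medskip
  \emph{Sets of the third and fourth kind.} For each triple, the sets of the third kind are those
  given by Lemma \ref{l:hyperplanes}. Their total weight is $O(\sigma^{1/2}L^{-n})$. Call $z$
  \emph{good} for the triple if it is admissible and lies in none of them. A good point satisfies
  $N(z,K_{i_0})\ll\mu_LK_{i_0}$.

  By $(*)$ there is a constant $C_1=C_1(P)$ such that $|s|\leq1$ and $|P(g_\xi x)|<1$ imply
  $|d|\leq C_1$. For a gap $J$ let $W_J$ be the set of good points $z$ such that, for some
  $H_x\in\mathcal H$ within $C_1$ of $z$, we have $P(g_\xi x)\in J$. These are the sets of the fourth
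  kind.

  By $(*)$, the part of $W_J$ that comes from one $H_x$ lies in a slab of width $O(|J|)$. Suppose
  that a ball of radius $K_{i_0}/4$ comes within $|J|$ of a point $z_0\in W_J$. Every $H_x$ whose
  part comes within $|J|$ of this ball passes within $K_{i_0}$ of $z_0$, and there are
  $O(\mu_LK_{i_0})$ such hyperplanes. Hence $W_J$ is $(|J|,K_{i_0}/4,O(\mu_L|J|))$-thin. Since
  $K_{i_0}\leq(L^{2n}/\sigma)^{AB}$, its weight is
  \[ \ll\mu_L|J|^{1-\eta}K_{i_0}^\eta\leq\sigma^{-1}\mu_L|J|^{1/2}L^{\gamma/2}. \]

  In the coordinate $\xi$ the sets of the third and fourth kind have $\rho\leq1$, and their
  resolutions are $L/(\lambda T^n)$ and $|J|L/(\lambda T^n)$. For fixed $L$, $\theta$ and $J$, each
  of these numbers falls into a given range $(2^{-l},2^{1-l}]$ for at most one $T$. By
  \eqref{eq:patches}, the total weight in any such range is therefore
  \begin{equation} \label{eq:total}
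    \ll\sum_L\#\Theta_L\Big(\sigma^{1/2}L^{-n}+\sigma^{-1}\mu_LL^{\gamma/2}\sum_J|J|^{1/2}\Big)
    \ll\sigma^{1/2}+\sigma^{-1}c_0.
  \end{equation}
  Choose $\sigma$, and then $c_0$, so small that the quantities estimated in \eqref{eq:meanPsi} and
  \eqref{eq:total} are less than $\delta/4$. This proves $1)$. Moreover, Lemma \ref{l:thin} gives a
  point $\xi$ of the unit ball outside all the sets of the four kinds.

  \medskip
  \emph{This point satisfies $2)$.} Suppose that $x\in\Lambda'$ and that $v=g_\xi x$ has
  $P(v)\in J$ for some gap $J$. As $\xi$ avoids the sets of the second kind, $v\notin\mathcal D_u$.
  Thus
  \[ 1\geq t(v)\geq8(\sigma|v|^\kappa)^{-1/(2n)}\geq|v|^{-1/2}, \]
  and in particular $|v|\geq T_0$ is large. On the segment $\{v+su:|s|\leq1\}$ we therefore have
  $t\geq t(v)/2$ and $|\partial_uP|>1$. Since $|P(v)|<1$, the segment contains a zero $y$ of $P$.

  Define dyadic $T$ and $L$ by $T\leq|y|<2T$ and $1/(2L)<t(y)\leq1/L$. Then $|v|\leq4T$ and
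  $L\leq2/t(v)$, so \eqref{eq:long} holds. By the maximality of $\Theta_L$, the point $y$ lies in
  the piece of some triple $(T,L,\theta)$. By $(*)$, the point $z$ corresponding to $\xi$ is within
  $C_1$ of $H_x$; in particular $H_x\in\mathcal H$. As $\xi$ avoids the sets of the first and third
  kind, $z$ is good for this triple. Hence $z\in W_J$, a contradiction.
\end{proof}

\subsection{Induction lemma}

Fix $\sigma$ and $c_0$ as in Lemma \ref{l:avoid}, and $F$ as in Theorem \ref{t:main}. By a
\emph{density} we mean a continuous non-negative function on $X\times\Sigma$ with compact support
and integral $1$.

\begin{lemma} \label{l:induction}
  Let $\varphi$ be a density with $\int\varphi\Psi<\delta/2$, and let $J\subset F$ be a non-empty
  bounded open interval. Then there is a density $\varphi'$ such that

  $1)$ $\supp\varphi'\subset\supp\varphi$;

  $2)$ $\int\varphi'\Psi<\delta/2$;

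  $3)$ for every $(\Lambda,u)\in\supp\varphi'$ there is a $v\in\Lambda'$ with
  $P(g_{u,\xi}\,v)\in J$ for all $|\xi|\leq1$.
\end{lemma}

\begin{proof}
  In this proof $T\to\infty$, and implied constants may depend on $J$ and $\varphi$. Fix non-zero
  continuous functions $\chi_1,\chi_2,\chi_3\geq0$ supported in $[1,2]$, in $[-1,1]$ and in the
  middle third of $J$ respectively, with $\chi_2=1$ on $[-1/2,1/2]$. Put
  \[ f_{T,u}(x)=c(T,u)\,\chi_1\big(\langle x,u\rangle/T\big)\,
     \chi_2\big(T^{n/2}|\pi_ux|\big)\,\chi_3\big(P(x)\big), \]
  where $c(T,u)$ is chosen so that $\int f_{T,u}=\zeta(n)$.

  To estimate $c(T,u)$, note that $\nabla P(u)\perp u$, and that for
  $T\leq\langle x,u\rangle\leq2T$ and $|\pi x|\leq T^{-n/2}$ we have
  \[ P(x)=\langle x,u\rangle^{n-1}\langle\nabla P(u),\pi x\rangle+O(T^{-2}). \]
  So $\chi_3(P(x))\gg1$ when the component of $\pi x$ along $\nabla P(u)$ runs over a certain
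  interval of length $\gg T^{1-n}$, lying at distance $O(T^{1-n})=o(T^{-n/2})$ from zero.
  Integrating over the other $n-1$ coordinates, we get
  \begin{equation} \label{eq:c}
    c(T,u)\ll\big(T\cdot T^{1-n}\cdot T^{-n(n-2)/2}\big)^{-1}=T^{(n/2+1)(n-2)}.
  \end{equation}

  If $x\in\supp f_{T,u}$ and $|\xi|\leq3$, then $g_\xi x-x$ is a multiple of $u$ of length
  $O(T^{-n/2})$. By \eqref{eq:du}, $P(g_\xi x)-P(x)\ll T^{-2}$. So for large $T$
  \begin{equation} \label{eq:pinned}
    P(g_{u,\xi}\,x)\in J\qquad(x\in\supp f_{T,u},\ |\xi|\leq3).
  \end{equation}
  The values $P(-g_{u,\xi}\,x)$ also lie in $F$, by the symmetry assumed for odd $n$. By the
  definition of $h_u$ it follows that
  \begin{equation} \label{eq:vanish}
    h_u(\pm g_{u,\xi}\,x)=0\qquad(x\in\supp f_{T,u},\ |\xi|<2).
  \end{equation}

  The function $w_T(\Lambda,u)=\widehat{f_{T,u}}(\Lambda)$ is continuous and non-negative, and its
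  integral is $1$ by \eqref{eq:SR}. We shall prove that
  \begin{equation} \label{eq:limits}
    \int\varphi w_T\to1,\qquad\int\varphi\Psi w_T\to\int\varphi\Psi.
  \end{equation}
  Then $\varphi'=\varphi w_T/\int\varphi w_T$ satisfies $1)$ and $2)$ for large $T$. At every point
  of its support, $\Lambda'$ contains a vector $v$ with $T\leq\langle v,u\rangle\leq2T$,
  $|\pi v|\leq T^{-n/2}$ and $P(v)\in\supp\chi_3$, since this is a closed condition on
  $(\Lambda,u)$. The estimate that led to \eqref{eq:pinned} then gives $3)$.

  \medskip
  \emph{Weak convergence of $w_T$.} If $f_{T,u}(g_{u,\xi}\,x)\neq0$ for some $|\xi|\leq2$, then
  $|x|\geq T/2$ and $|\pi_ux|\leq T^{-n/2}$. For fixed $x$ this confines $u$ to a subset of $\Sigma$
  of measure $O(T^{-(n/2+1)(n-2)})$. So by \eqref{eq:c} the functions
  \[ \Phi_T(x)=\int f_{T,u}(x)\,du,\qquad
     \Phi^*_T(x)=\iint_{|\xi|<2}f_{T,u}(g_{u,-\xi}\,x)\,d\xi\,du \]
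  are bounded in $L^\infty(\R^n)$ uniformly in $T$. They are bounded in $L^1$ too, hence in $L^2$.

  Let $\psi$ be a continuous function on $\Sigma$. The functions $\int\psi(u)f_{T,u}\,du$ are
  dominated by a multiple of $\Phi_T$, and their supports go to infinity. So they tend to zero weakly
  in $L^2(\R^n)$. By \eqref{eq:variance}, the map $f\mapsto\widehat f-\zeta(n)^{-1}\int f$ extends to
  a bounded operator from $L^2(\R^n)$ to $L^2(X)$. Therefore
  \[ \int\psi(u)w_T(\,\cdot\,,u)\,du\to\int\psi\,du\qquad\text{weakly in }L^2(X). \]
  Sums of products of functions of $\Lambda$ and of $u$ are uniformly dense in $C_c(X\times\Sigma)$,
  and $\int w_T=1$. Hence
  \begin{equation} \label{eq:weak}
    \int\phi\,w_T\to\int\phi\qquad\text{for all }\phi\in C_c(X\times\Sigma).
  \end{equation}
  This gives the first relation in \eqref{eq:limits}. For the second we treat the two terms of
  $\Psi$ separately.

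  \medskip
  \emph{The term with $q$.} For a non-negative $k\in L^2(X)$, the invariance of the measure on $X$
  and \eqref{eq:variance} give
  \[ \iint w_T(\Lambda,u)\int_{|\xi|<2}k(g_{u,\xi}\Lambda)\,d\xi\,d\Lambda\,du=
     \int_Xk\,\widehat{\Phi^*_T}\,d\Lambda\ll\|k\|_2. \]
  The same bound holds with $1$ in place of $w_T$. Apply it to $k=|q-q'|$, where $q'\in C_c(X)$ is
  close to $q$ in $L^2$. For $q'$ the required convergence follows from \eqref{eq:weak}, so it holds
  for $q$.

  \medskip
  \emph{The term with $h_u$.} Take $h'\in C_c(\Sigma\times\R^n)$ close to $h$ in $L^1$, and put
  $k_u=|h_u-h'_u|$. For large $T$ the relation \eqref{eq:vanish} holds for $k_u$ as well. So in the
  product $\widehat{f_{T,u}}(\Lambda)\,\widehat{k_u}(g_{u,\xi}\Lambda)$ the pairs of equal or opposite
  vectors contribute nothing, and \eqref{eq:SR} gives
  \[ \int_Xw_T(\Lambda,u)\,\widehat{k_u}(g_{u,\xi}\Lambda)\,d\Lambda=\frac1{\zeta(n)}\int k_u=
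     \int_X\widehat{k_u}(g_{u,\xi}\Lambda)\,d\Lambda\qquad(|\xi|<2). \]
  Thus replacing $h$ by $h'$ changes both integrals in the second relation of \eqref{eq:limits} by
  $O(\|h-h'\|_1)$. For $h'$ the convergence again follows from \eqref{eq:weak}. This proves
  \eqref{eq:limits}.
\end{proof}

We can now finish the proof. Take a continuous function on $X\times\Sigma$ with compact support,
values in $[0,1]$ and integral greater than $1/2$, and normalize it to a density $\varphi_0$. By
statement $1)$ of Lemma \ref{l:avoid}, $\int\varphi_0\Psi<\delta/2$. This is the base of the
induction.

Let $J_1,J_2,\ldots$ be all the open intervals with rational endpoints that lie in $F$. Applying
Lemma \ref{l:induction} to them in turn, we get densities $\varphi_1,\varphi_2,\ldots$ with nested
supports and $\int\varphi_j\Psi<\delta/2$. Since $\Psi$ is lower semicontinuous, the sets
\[ \supp\varphi_j\cap\{\Psi\leq\delta/2\} \]
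are compact. They are non-empty and nested, so they have a common point $(\Lambda,u)$.

By statement $2)$ of Lemma \ref{l:avoid}, there is a $\xi$ with $|\xi|\leq1$ such that all the
values of $P$ at primitive vectors of $g_{u,\xi}\Lambda$ lie in $F$. By statement $3)$ of Lemma
\ref{l:induction}, every $J_j$ contains one of these values. As $F$ is the closure of its interior,
the values are dense in $F$. Theorem \ref{t:main} is proved.

\begin{remark}
  For $c>0$ the lattices of Theorem \ref{t:ray} given by this proof correspond to nonsingular forms
  whose values at integer points miss $(-c,c)$, apart from the value at the origin, and are dense in
  the rest of the line. Such forms are not proportional to rational ones. So the alternative
  ``discrete or dense'' of Theorem \ref{t:DM} fails for nonsingular forms of critical degree.
\end{remark}

\begin{remark}
  Nonsingularity enters through Lemma \ref{l:volume}, which is false for $x_1\cdots x_n$. The
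  argument therefore says nothing about the conjecture of Cassels and Swinnerton-Dyer. It also does
  not determine the right endpoint of the ray, or the structure of the spectra beyond it.
\end{remark}

\end{document}
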